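\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Random Permutations Become Universal Strictly Between $n^2/4$ and $n^2/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a permutation $n$-universal if all $n!$ patterns of length $n$ occur in
it. We show that a uniformly random permutation of length
$\lceil0.499n^2\rceil$ fails to be $n$-universal with probability at most
$e^{-cn}$. This improves both the length and the failure probability in a
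recent theorem of Chen and Wang. We also show that a random permutation of
length $\lceil(1/4+10^{-15})n^2\rceil$ is, with high probability, not
$n$-universal. This disproves Alon's conjecture that the threshold is
$n^2/4$.
\end{abstract}

\maketitle

\section*{Declaration on the usage of generative AI}
The proofs and the text of this paper were produced by an AI system. No
argument relies on a computer search, and each numerical inequality can be
checked with a calculator.

\section{Introduction}
A structure is universal for a family when every member of the family can be
found inside it. Since the work of Rado~\cite{Rado}, two questions have
recurred: how small a universal structure can be, and when a random structure
becomes universal. Montgomery~\cite{Montgomery} answered the second, up to a
constant factor, for spanning trees of bounded degree. Alon~\cite{Alon2017}
answered both asymptotically for induced subgraphs. There, a random graph
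contains all $n$-vertex graphs essentially as soon as it contains the clique
and the independent set. One of our results is that the analogous statement
for permutations is false.

Let $\mathfrak S_n$ be the set of permutations of $[n]=\{1,\ldots,n\}$. We say
that $\sigma\in\mathfrak S_N$ \emph{contains} the \emph{pattern}
$\pi\in\mathfrak S_n$ if some subsequence of $\sigma$ has its terms in the same
relative order as $\pi$, and that it \emph{avoids} $\pi$ otherwise. It is
\emph{$n$-universal} if it contains all of $\mathfrak S_n$. The \emph{direct
sum} $\alpha\oplus\beta$ consists of $\alpha$ followed by a copy of $\beta$ on
larger values. We write $\iota_j$ for the increasing permutation of length
$j\ge0$, and $\sigma_N$ for a uniformly random element of $\mathfrak S_N$. An
event holds \emph{with high probability} if its probability tends to one.

Let $a_N(\pi)$ count the permutations of length $N$ that avoid $\pi$. For fixed
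$\pi$ this number is at most exponential in $N$~\cite{MarcusTardos}, but the
base can be superpolynomial in the length of $\pi$~\cite{Fox}. Monotone
patterns are known not to be the easiest to avoid. B\'ona~\cite{Bona} proved
that $a_N(1324)>a_N(1234)$ for $N\ge7$, and results of
Jel\'inek~\cite{Jelinek} and of Burstein and Pantone~\cite{BursteinPantone}
give $a_N(\alpha\oplus21\oplus\beta)\ge a_N(\alpha\oplus12\oplus\beta)$ for all
$\alpha$ and $\beta$; see~\cite{JelinekKarpilovskij}. These inequalities do not
say whether the length needed to contain a long pattern changes by a constant
factor.

Write $u(n)$ for the length of a shortest $n$-universal permutation. For large
$n$,
\[
  (1.000076/e^2)n^2\le u(n)\le\lceil(n^2+1)/2\rceil.
\]
The lower bound is due to Chroman, Kwan and Singhal~\cite{CKS}, and the upper
bound to Engen and Vatter~\cite{EngenVatter}, who refined a construction of
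Miller~\cite{Miller}. Eriksson, Eriksson, Linusson and W\"astlund~\cite{EELW}
conjectured that $u(n)\sim n^2/2$. Hunter~\cite{Hunter} has announced the bound
$u(n)\le\frac{15}{32}n^2+O(n)$.

In the random setting, $\sigma_N$ contains $\iota_n$ only once $N$ reaches
$(1/4+o(1))n^2$, by the theorem of Logan and Shepp~\cite{LoganShepp} and
Vershik and Kerov~\cite{VershikKerov}. Alon conjectured that, for every fixed
$\eps>0$, length $(1+\eps)n^2/4$ already gives $n$-universality with high
probability~\cite{Arratia,Alon2016}. He and Kwan~\cite{HeKwan} showed that
$2000n^2\log\log n$ suffices, and recorded the weaker conjecture that each
single pattern appears at length $(1/4+o(1))n^2$
\cite[Conjecture~5.3]{HeKwan}. Chen and Wang~\cite{ChenWang} recently proved
that $32n^2$ suffices, with failure probability $\exp(-\Omega(n/\log n))$. They
also sketched an extension to $(1+\eps)n^2$, and explained why their searches
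cannot pass the constant $1$.

More is known if only one pattern is sought. Altschuler, Dubroff and
Tikhomirov~\cite{ADT} found the optimal online algorithm for embedding a given
pattern. For the worst pattern it needs length $(c_++o(1))n^2$, where
$0.50547\le c_+\le0.50568$. Our first theorem finds all patterns at once, at a
length below this.

\begin{theorem}\label{thm:upper}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$
and all $N\ge0.499n^2$,
\[
  \Pr\bigl(\sigma_N\text{ is not }n\text{-universal}\bigr)\le e^{-cn}.
\]
\end{theorem}

Our second theorem disproves Alon's conjecture, together with its
single-pattern version. Let $\tau_m$ be the direct sum of $m$ copies of $1324$.

\begin{theorem}\label{thm:lower}
If $N\le\lceil(1/4+10^{-15})n^2\rceil$, then with high probability $\sigma_N$
avoids $\tau_{\lfloor n/4\rfloor}$. In particular, with high probability it is
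not $n$-universal.
\end{theorem}

Thus the threshold for universality lies between $n^2/4$ and $n^2/2$, and is
separated from each by a constant factor. Theorem~\ref{thm:upper} also gives
$u(n)\le\lceil0.499n^2\rceil$, contrary to the conjecture of~\cite{EELW},
although the bound announced by Hunter is stronger for that problem. We do not
determine the true constant; see Section~\ref{sec:remarks}.

To prove Theorem~\ref{thm:upper}, we let small groups of consecutive values
share a horizontal band, which is divided up as the entries are placed. This
recursive division, and its analysis through square roots of expected costs,
come from~\cite{ADT}. We gain by looking ahead whenever this exposes only space
that will never be needed, much as in Kingman's greedy bound for increasing
subsequences~\cite{Kingman}. To handle all patterns at once, we run shifted
copies of the search, as in~\cite{CibulkaKyncl,HeKwan}, and follow Chen and
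Wang in taking a union bound over short tests instead of whole patterns. The
new difficulty is that an adaptive search has long chains of dependence. We
cut them by treating blocks of the pattern in a bounded number of rounds, with
rapidly increasing block lengths.

Theorem~\ref{thm:lower} starts from B\'ona's comparison of $1324$ with $1234$.
We show that each copy of $1324$ costs as much as $4+10^{-14}$ or more steps of
an increasing sequence, on average. The passage from a strict local inequality
to a strict inequality between growth constants is in the spirit of van den
Berg and Kesten~\cite{BergKesten}. We recall seeing sums of copies of $21$
suggested informally as a test of Alon's conjecture, but we know of no earlier
disproof.

\section{Poisson point sets}
All Poisson processes below have intensity one, and $|\cdot|$ denotes
cardinality, length or area as appropriate. A finite planar set in which no two
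points share a coordinate determines a permutation, and we apply the words
\emph{contains}, \emph{avoids} and \emph{universal} to such sets. The following
lemma is obtained by generating both objects from one sequence of independent
uniform points and applying the Chernoff bound.

\begin{lemma}\label{lem:poisson}
Fix $\eps\in(0,1)$, and let $X$ be a Poisson process in an axis-parallel
rectangle of area $a$. There is a coupling under which, with probability
$1-e^{-\Omega_\eps(a)}$, the permutation $\sigma_N$ contains the permutation of
$X$ if $N\ge(1+\eps)a$, and is contained in it if $N\le(1-\eps)a$.
\end{lemma}

The Mecke formula~\cite[Chapter~4]{LastPenrose} states that, for a Poisson
process $X$ in a region $Q$ and a measurable $f\ge0$,
\begin{equation}\label{eq:mecke}
  \E\sum_{Y\subseteq X,\ |Y|=k}f(X\setminus Y,Y)
  =\frac1{k!}\int_{Q^k}\E f(X,\{z_1,\ldots,z_k\})\,dz.
\end{equation}
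The case $k=1$ shows that if $z$ is the almost surely unique point of $X$
minimising a fixed function $\psi$, then, given $z$, the process is still
Poisson on $\{\psi>\psi(z)\}$. We need one more standard consequence.

\begin{lemma}\label{lem:region}
Let $X$ be a Poisson process in a bounded region $Q$, and let
$R=R(X)\subseteq Q$ depend measurably on $X$. Suppose that $R(X')=R(X)$
whenever the finite sets $X$ and $X'$ differ only inside $R(X)$. Then $R$ is
determined by $X\setminus R$, and conditionally on $X\setminus R$ the set
$X\cap R$ is a Poisson process in $R$.
\end{lemma}

\begin{proof}
Let $Y\subseteq X$ and $X'=X\setminus Y$. By the hypothesis, $Y=X\cap R(X)$ if
and only if $X'\cap R(X')=\emptyset$ and $Y\subseteq R(X')$, and in that case
$R(X')=R(X)$. Summing \eqref{eq:mecke} over $k$ therefore gives
\[
  \E f(X\setminus R,X\cap R)
  =\E\bigl[\one_{\{X\cap R=\emptyset\}}\,e^{|R|}\,\bar f(X)\bigr],
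\]
where $\bar f(X')$ is the mean of $f(X',Y)$ over a Poisson process $Y$ in
$R(X')$. The same identity, applied to the function $(X',Y)\mapsto\bar f(X')$,
shows that the right-hand side equals $\E\bar f(X\setminus R)$.
\end{proof}

Finally, we use Finner's generalisation of H\"older's inequality.

\begin{lemma}[\cite{Finner}]\label{lem:finner}
Let $Y_1,\ldots,Y_m\ge0$ be functions of a finite family of independent random
elements. If each element is an argument of at most $\Delta\ge1$ of the
functions, then $\E\prod_iY_i^{1/\Delta}\le\prod_i(\E Y_i)^{1/\Delta}$.
\end{lemma}

\section{Selection rules}
Suppose that one entry of a pattern is to be placed at a height in $(0,1)$, and
that $p$ further entries must later fit below it and $q$ above it. The next
lemma says which point to select. The quantity $s_k^2/\ell$ will bound the
expected horizontal distance needed to place $k$ entries in an interval of
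length $\ell$. Throughout, put
\[
  \gamma=0.70639,\qquad\text{so that}\quad\gamma^2<0.499.
\]

\begin{lemma}\label{lem:rules}
There are numbers $s_0=0$, $s_1=1$, $s_2,\ldots$ with $0\le s_k\le\gamma(k+1)$
and the following property. For all integers $p,q\ge0$ there are a closed
interval $J\subseteq[0,1]$ of positive length and a continuous function
$V\colon J\to[0,\infty)$ such that:
\begin{enumerate}[\upshape(i)]
\item if $p>0$, then $0\notin J$ and $V$ is nonincreasing, and if $q>0$, then
$1\notin J$ and $V$ is nondecreasing;
\item if $(x,y)$ minimises $x+V(y)$ among the points of a Poisson process in
$(0,\infty)\times J$, then
\begin{equation}\label{eq:rule}
  \E\left[x+\frac{s_p^2}{y}+\frac{s_q^2}{1-y}\right]\le s_{p+q+1}^2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi(s)=s+0.432s^{-1/3}$, which is increasing on $[1,\infty)$. Put
$s_2=1.74$, and for $k\ge3$ define $s_k\ge1$ by $\phi(s_k)=\gamma(k+1)$.
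Evaluating $\phi$ gives
\[
  \phi(s_2)<3\gamma,\qquad 2.50752<s_3<2.51,\qquad s_4>3.235.
\]
Hence $s_k<\phi(s_k)\le\gamma(k+1)$ for $k\ge2$. Since
$\phi(s+\gamma)\le\phi(s)+\gamma$, we also have $s_{k+1}\ge s_k+\gamma$ for
$k\ge2$. By reflection we may assume $p\le q$. Write $a=s_q$ and $b=s_p$, and
call the left-hand side of \eqref{eq:rule} the \emph{cost}. If $p=q=0$, then
$J=[0,1]$ and $V=0$ give cost $1$.

\smallskip\noindent\emph{Case 1: $p=0<q$.}
Take $V(y)=a^2/(1-y)$, at first on all of $[0,1)$. The cost is then the
expected minimum of $x+V(y)$. The region where $x+V(y)\le a^2+u$ has area
$v=u-a^2\log(1+u/a^2)$, so the cost is $a^2+\int_0^\infty e^{-v}\,du$. For
$q=1$ this equals $3<s_2^2$. In general $du=(1+a^2/u)\,dv$ and
$v\le u^2/(2a^2)$, so the cost is at most
\[
  a^2+\int_0^\infty\Bigl(1+\frac a{\sqrt{2v}}\Bigr)e^{-v}\,dv
  <a^2+1.2534a+1.
\]
The last expression is less than $6.21<s_3^2$ for $q=2$, and less than
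$10.45<s_4^2$ for $q=3$. For $q\ge4$ we have $a>3.235$, and it is less than
$(a+\gamma)^2\le s_{q+1}^2$. These inequalities are strict. By dominated
convergence they remain true when $V$ is restricted to $J=[0,1-\kappa]$ for a
small enough $\kappa>0$.

\smallskip
In the remaining cases $p,q\ge1$, and we take $V=0$ and $J\subset(0,1)$. The
rule selects the leftmost point with height in $J$, and its cost is
\begin{equation}\label{eq:cost}
  \frac1{|J|}\Bigl(1+\int_Jh(y)\,dy\Bigr),\qquad
  h(y)=\frac{b^2}y+\frac{a^2}{1-y}.
\end{equation}

\smallskip\noindent\emph{Case 2: $p=q=1$.}
The interval $J=[1/5,4/5]$ has cost $\frac53(1+4\log2)<2.50752^2<s_3^2$.

\smallskip\noindent\emph{Case 3: $p\ge2$, or $(p,q)=(1,2)$.}
Put $S=a+b$ and $\delta=(9S/(128ab))^{1/3}$, and let $J$ be the interval on
which $h\le(S+\delta)^2$. The minimum of $h$ is $S^2$. Solving a quadratic
shows that, for $v\ge0$, the set where $h\le(S+v)^2$ has length
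\[
  \frac{\sqrt{v(2S+v)(2a+v)(2b+v)}}{(S+v)^2}
  \ge\frac{\sqrt{8abv/S}}{S+v}.
\]
Here we used $(2a+v)(2b+v)=4ab+2Sv+v^2\ge4ab(S+v)^2/S^2$. Consequently
\[
  \int_J\bigl((S+\delta)^2-h(y)\bigr)\,dy
  \ge\int_0^\delta2\sqrt{8abv/S}\,dv=1,
\]
and \eqref{eq:cost} is at most $(S+\delta)^2$. For $(p,q)=(1,2)$ we have
$S+\delta<3.23<s_4$, as required.

For $p\ge2$, put $\lambda=(a/S)^{1/3}$ and $\nu=(b/S)^{1/3}$. As
$\lambda^3+\nu^3=1$,
\[
  (1-\lambda)(1-\nu)
  =\frac{\lambda^3\nu^3}{(1+\lambda+\lambda^2)(1+\nu+\nu^2)}
  \le\frac{(\lambda\nu)^2}9\le\frac{4^{-2/3}}9<0.0441.
\]
Since $0.432\cdot0.9559>(9/128)^{1/3}$, it follows that
\[
  0.432\bigl(a^{-1/3}+b^{-1/3}-S^{-1/3}\bigr)
  =0.432\,\frac{1-(1-\lambda)(1-\nu)}{\lambda\nu S^{1/3}}
  \ge\frac{(9/128)^{1/3}}{\lambda\nu S^{1/3}}=\delta.
\]
Therefore $\phi(S+\delta)\le\phi(a)+\phi(b)\le\gamma(p+q+2)$, which means that
$S+\delta\le s_{p+q+1}$.

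\smallskip\noindent\emph{Case 4: $p=1$ and $q\ge3$.}
Here $a>2.5$. Put $r=\sqrt{a^2+0.28}$, $L=r+1.4$ and $t=r+0.05$, and take
$J=[0.45/L,\,2.25/L]$. With $z=0.81/t^2<0.12$, the cost \eqref{eq:cost} divided
by $L$ is
\begin{equation}\label{eq:leaf}
  \frac{1+\log5}{1.8}+\frac{a^2}{1.8}\log\frac{t+0.9}{t-0.9}
  <1.45+\frac{a^2}t\Bigl(1+\frac z3+\frac{z^2}{5(1-z)}\Bigr).
\end{equation}
We have $t>2.6$ and $a^2<t^2-0.53$, so
\[
  a^2\Bigl(\frac z3+\frac{z^2}{5(1-z)}\Bigr)
  \le0.27\Bigl(1-\frac{0.53}{t^2}\Bigr)\Bigl(1+\frac{0.56}{t^2}\Bigr)<0.2775.
\]
As $a^2+0.2775=t(r-0.05)$, the right-hand side of \eqref{eq:leaf} is less than
$L$. Thus the cost is less than $L^2$.

It remains to show that $L\le s_{q+2}$, or equivalently that
$\phi(L)\le\phi(a)+2\gamma$. The function $a\mapsto a(1-(1+1.4/a)^{-1/3})$ is
increasing, by concavity of $u\mapsto1-(1+1.4u)^{-1/3}$, and exceeds $0.344$ at
$a=2.5$. Using $a+1.4\le L\le a+1.4+0.14/a$ and then the AM--GM inequality, we
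get
\begin{align*}
  a\bigl(\phi(a)+2\gamma-\phi(L)\bigr)
  &\ge0.01278a+3\cdot0.0495\,a^{-1/3}-0.14\\
  &\ge4\bigl(0.01278\cdot0.0495^3\bigr)^{1/4}-0.14>0.\qedhere
\end{align*}
\end{proof}

\section{Proof of \texorpdfstring{Theorem~\ref{thm:upper}}{the upper bound}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Choose a large integer $K$ and a small $\eta>0$ such that
\[
  C:=\gamma^2(1+1/K)^2+5\eta\qquad\text{satisfies}\qquad(1+\eta)C<0.499.
\]
Put $\rho=\eta/(2K^2)$, and choose an integer $D$ with $(1-\rho)^{D-1}\le\rho$.
All implicit constants depend only on $K$, $\eta$ and $D$. Set
\[
  b_1=\lceil(\log n)^2\rceil,\qquad b_{d+1}=b_d^2\quad(1\le d<D).
\]
Rounding $n$ up to a multiple of $Kb_D$, with the $b_d$ kept fixed, changes it
by a factor $1+o(1)$. So we may assume that $Kb_D$ divides $n$. Let $X$ be a
Poisson process in the plane. By Lemma~\ref{lem:poisson}, it is enough to show
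that the part of $X$ in $[0,Cn]\times[0,(1+\eta)n]$ is $n$-universal with
probability $1-e^{-\Omega(n)}$.

\medskip\noindent\emph{Step 1: groups and blocks.}
Fix $\pi\in\mathfrak S_n$, and identify its entries with their positions. Split
the entries into $n/K$ \emph{groups}, each consisting of $K$ consecutive
values. We will also partition the positions into intervals, called
\emph{blocks}, with lengths in $\{b_1,\ldots,b_D\}$. A block of length $b_d$
has \emph{level} $d$. A group is \emph{spoiled} if it meets two different
blocks of the same level.

We claim that the blocks can be chosen so that at most $\eta n/K$ groups are
spoiled. For each $d$, cut $[n]$ into consecutive intervals of length $b_d$;
these partitions are nested. Mark every interval of length $b_1$, and mark each
longer one independently with probability $\rho$. Take the maximal marked
intervals as blocks, and consider two positions $i$ and $j$. The block of $i$
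has level $1$ with probability $(1-\rho)^{D-1}\le\rho$. Given that it has level
$d\ge2$ and does not contain $j$, the interval of length $b_d$ containing $j$
is marked with probability $\rho$. So $i$ and $j$ lie in different blocks of
the same level with probability at most $2\rho$. Each group is thus spoiled
with probability at most $2\rho K^2=\eta$, which proves the claim.

Fix such a choice of blocks, and break every spoiled group into $K$ groups of
size one. Now no group meets two blocks of the same level. Give each group $G$
the \emph{band} $(\min\pi(G)-1,\max\pi(G))$. The bands are disjoint intervals
with integer endpoints, and the band of $G$ has length $|G|$.

\medskip\noindent\emph{Step 2: an ideal search.}
Treat the blocks in order of increasing level, breaking ties from left to
right, and treat the entries of each block from left to right. Each entry will
receive a height in the band of its group. At any moment, the heights assigned
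so far cut each band into \emph{gaps}. The relative order of the values
dictates a gap for each untreated entry. Call a gap \emph{active} if some
untreated entry belongs to it. When entry $i$ is reached, let $I_i$ be its gap.
Let $p_i$ and $q_i$ be the numbers of other untreated entries belonging to
$I_i$ whose values are respectively smaller and larger than $\pi(i)$.

In the \emph{ideal search}, each block has its own independent Poisson process
in $(0,\infty)\times(0,n)$, and a cursor that starts at $0$. To treat $i$ when
the cursor is at $x_0$, map $(x_0,\infty)\times I_i$ onto
$(0,\infty)\times(0,1)$ by the area-preserving map
\[
  (x,y)\mapsto\bigl(|I_i|(x-x_0),\ (y-\inf I_i)/|I_i|\bigr),
\]
and select a point by the rule of Lemma~\ref{lem:rules} for $(p_i,q_i)$. Give
$i$ the height of this point, and move the cursor to its first coordinate. Let
$\xi_i$ be the distance moved.

Given all selections so far, the process of the current block is still Poisson
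to the right of the cursor, at heights in active gaps. This follows by
induction from the remark after \eqref{eq:mecke}. Indeed, selecting $(x,y)$
reveals, in the new coordinates, only that there is no point $(x',y')$ with
$x'+V(y')<x+V(y)$. If $x'>x$, this inequality forces $V(y')<V(y)$. By
Lemma~\ref{lem:rules}(i), the height $y'$ then lies in a part of $I_i$ that is
no longer active.

Hence, given the past, the joint law of $\xi_i$ and the height of $i$ depends
only on $I_i$, $p_i$ and $q_i$. It follows that the families $(\xi_i)_{i\in G}$
are independent for different groups $G$. For a group $G$, consider the sum of
$s_k^2/|I|$ over its active gaps $I$, where $k$ is the number of untreated
entries belonging to $I$. This sum starts at $s_{|G|}^2/|G|$ and ends at $0$.
By \eqref{eq:rule}, treating $i\in G$ lowers its expectation by at least
$\E\xi_i$. Therefore
\begin{equation}\label{eq:total}
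  \sum_{i=1}^n\E\xi_i\le\frac nK\cdot\frac{s_K^2}K+\eta n
  \le\bigl(\gamma^2(1+1/K)^2+\eta\bigr)n.
\end{equation}

Only finitely many rules are used, and each band is cut at most $K$ times. So
Lemma~\ref{lem:rules}(i) bounds the lengths of active gaps below by a positive
constant. As each $V$ is bounded, there is a constant $\Lambda$ such that no
rule prefers a point to an admissible point lying more than $\Lambda$ to its
left. In particular, given the past, $\xi_i$ is at most $\Lambda$ plus an
exponential variable of bounded mean. For a block $B$, put
$T_B=\sum_{i\in B}\xi_i$. Collecting the terms by group writes $T_B$ as a sum
of at most $|B|$ independent variables with uniformly exponential tails. Thus
$\E T_B=O(|B|)$, and Bernstein's inequality gives a constant $c_1>0$ with
\begin{equation}\label{eq:block}
  \Pr(T_B>\E T_B+\eta|B|)\le e^{-c_1|B|}.
\end{equation}

\medskip\noindent\emph{Step 3: shifted searches.}
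Give each block $B$ a vertical strip of width
$w_B=\lceil\E T_B+2\eta|B|\rceil$. Lay these strips side by side, starting from
the vertical axis, in the left-to-right order of the blocks. By
\eqref{eq:total}, their total width is at most $(C-\eta)n$ for large $n$.

Let $Z=\{0,1,\ldots,\lfloor\eta n\rfloor\}^2$. For $z\in Z$, the \emph{search
with shift $z$} follows the procedure of Step~2, except that each block uses
the points of $X-z$ in its strip, with the cursor starting at the left edge. A
block \emph{overflows} if at some step there is no point to select, or the
selected point is within distance $\Lambda$ of the right edge. The search then
stops. If no block overflows, the selected points form a copy of $\pi$, and
translating them by $z$ gives a copy in
$X\cap([0,Cn]\times[0,(1+\eta)n])$.

The \emph{cone} of $B$ is the smallest set of blocks that contains $B$ and,
with any block $B'$, contains every block of lower level that meets a group
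meeting $B'$. By Step~1, each entry of the cone has all earlier entries of its
group in the cone. So the search can be run on the cone alone, and it makes the
same selections there. Call the test $(B,z)$ \emph{bad} if the search with
shift $z$, run on the cone of $B$, reaches $B$ and overflows there. If none of
the tests with shift $z$ is bad, the full search with that shift succeeds.

Extend the points in each strip to the right by an independent Poisson process.
This couples the search with shift $z$ to an ideal search. By the choice of
$\Lambda$, the two agree until the first overflow, and an overflow in $B$
forces $T_B\ge w_B-\Lambda$. For large $n$, \eqref{eq:block} therefore gives
\begin{equation}\label{eq:test}
  \Pr\bigl((B,z)\text{ is bad}\bigr)\le e^{-c_1|B|}.
\end{equation}

Let $S_B$ be the union of the rectangles
$(\text{strip of }B')\times(\text{band of }G)$, over all blocks $B'$ in the
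cone of $B$ and all groups $G$ meeting $B'$. This is a union of unit lattice
squares, and the test $(B,z)$ depends only on the points of $X$ in $S_B+z$. If
$B$ has level $d$, its own rectangles have total area at most
$Kb_dw_B=O(b_d^2)$, and it shares a group with at most $Kb_d$ blocks of lower
level. Since $b_{d-1}^2=b_d$, induction on $d$ gives
\begin{equation}\label{eq:support}
  |S_B|=O(b_d^2)+Kb_d\cdot O(b_{d-1}^2)=O(b_d^2).
\end{equation}
The same induction shows that the cone has $O(b_d^2)$ entries.

\medskip\noindent\emph{Step 4: all patterns at once.}
The \emph{type} of $B$ lists, for each block of its cone, the level, the
endpoints of the strip, and the values and bands of the entries in order. The
type and the set $X$ determine which of the tests $(B,z)$ are bad. As $\pi$
ranges over $\mathfrak S_n$, at most $n^{O(b_D^2)}=e^{o(n)}$ types occur.

Fix the type of a block $B$ of level $d$, and let $N_B$ count the shifts $z$
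for which $(B,z)$ is bad. Each unit square lies in at most $\Delta=|S_B|$ of
the sets $S_B+z$. Apply Lemma~\ref{lem:finner} to the variables that equal
$e^{c_1b_d/2}$ when $(B,z)$ is bad and $1$ otherwise. By \eqref{eq:test},
\[
  \E\exp\Bigl(\frac{c_1b_dN_B}{2\Delta}\Bigr)
  \le\bigl(1+e^{-c_1b_d/2}\bigr)^{|Z|}\le2
\]
for large $n$. Markov's inequality, \eqref{eq:support} and $|Z|\ge\eta^2n^2$
now yield
\[
  \Pr\Bigl(N_B\ge\frac{|Z|b_d}n\Bigr)
  \le2\exp\Bigl(-\frac{c_1b_d^2|Z|}{2\Delta n}\Bigr)=e^{-\Omega(n)}.
\]
By a union bound over the types, with probability $1-e^{-\Omega(n)}$ we have
$N_B<|Z||B|/n$ for every block $B$ of every pattern. On this event, for each
$\pi$, the number of shifts having a bad test is less than
$\sum_B|Z||B|/n=|Z|$. Some shift therefore finds a copy of $\pi$.
\end{proof}

\section{Proof of \texorpdfstring{Theorem~\ref{thm:lower}}{the lower bound}}
This section is independent of the previous two. For points of the plane, write
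$p\prec q$ if $p$ is strictly smaller than $q$ in both coordinates. A set $R$
is \emph{order-convex} if $p\prec z\prec q$ and $p,q\in R$ imply $z\in R$. All
squares are open and axis-parallel. Put
\[
  \eps=\frac25,\qquad g=10^{-13}<\frac{\eps^{14}}{(7!)^2}.
\]
The first lemma is B\'ona's comparison of $1324$ with $1234$, carried out in an
order-convex region. The classes and the two permutations in its proof are
his~\cite{Bona,BonaBook}; compare also~\cite{Jelinek,BursteinPantone}.

\begin{lemma}\label{lem:swap}
Let $Y$ be a Poisson process in a bounded open order-convex set $R$. Then
\[
  \Pr(Y\text{ contains }1234)-\Pr(Y\text{ contains }1324)\ge0.
\]
If $R$ contains a square of side $\eps$, the difference is at least
$ge^{-|R|}$.
\end{lemma}

\begin{proof}
Fix $x_1<\cdots<x_k$ and $y_1<\cdots<y_k$, and consider the $k!$ sets of $k$
points that use exactly these coordinates. Put two of them in the same class if
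they have the same $\prec$-minimal points and the same $\prec$-maximal points.
Call a point \emph{inner} if it is neither minimal nor maximal. An inner point
lies between a minimal and a maximal point. So if one member of a class is
contained in $R$, then all are.

Each class has at most one member avoiding $1234$, because the inner points of
such a member must form a decreasing sequence. Each class also has at least one
member avoiding $1324$. To see this, take a member maximising the sum of $xy$
over its points $(x,y)$. Suppose that it has a copy $p,(x,y'),(x',y),q$ of
$1324$, where $x<x'$ and $y<y'$. Replace the two middle points by $(x,y)$ and
$(x',y')$. Both the old and the new middle points lie between $p$ and $q$, so
the minimal and maximal points are unchanged. But the sum has increased, a
contradiction.

Let $N_\beta$ be the number of our $k!$ sets that lie in $R$ and avoid $\beta$.
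We have shown that $N_{1324}\ge N_{1234}$. The permutations $3612745$ and
$3416725$ both avoid $1324$ and give sets in the same class. Hence
$N_{1324}\ge N_{1234}+1$ when $k=7$ and all the points $(x_i,y_j)$ lie in $R$.
Finally,
\[
  \Pr(Y\text{ avoids }\beta)=e^{-|R|}\sum_{k\ge0}
  \int_{\substack{x_1<\cdots<x_k\\y_1<\cdots<y_k}}N_\beta\,dx\,dy,
\]
and for $k=7$ the coordinates coming from a square of side $\eps$ have volume
$(\eps^7/7!)^2>g$.
\end{proof}

For $t>0$, let $P_t(\beta)$ be the probability that a Poisson process in
$(0,t)^2$ contains $\beta$. The empty permutation is always contained. For
$t\le0$, put $P_t(\beta)=0$ for every $\beta$.

\begin{lemma}\label{lem:step}
For every permutation $\alpha$, possibly empty, and all $j\ge0$ and $t>0$,
\[
  P_t(\alpha\oplus\iota_{j+4})-P_t(\alpha\oplus1324\oplus\iota_j)
  \ge g\max\bigl\{0,\ P_{t-\eps}(\alpha\oplus\iota_j)
                     -P_t(\alpha\oplus\iota_{j+1})\bigr\}.
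\]
\end{lemma}

\begin{proof}
Let $X$ be a Poisson process in $Q=(0,t)^2$. Let $A=A(X)$ be the set of
$z\in Q$ such that $\{p\in X:p\prec z\}$ contains $\alpha$. Let $A^*$ be the
set of $z\in Q$ such that $\{p\in X:z\prec p\}$ contains $\iota_j$. Then
$R=A\cap A^*$ is open and order-convex.

We check that $A$ satisfies the hypothesis of Lemma~\ref{lem:region}. Let $X'$
differ from $X$ only inside $A(X)$. A copy of $\alpha$ in $X'$ below $z$ either
lies in $X$ or uses a point of $A(X)$, and in both cases $z\in A(X)$.
Conversely, let $z\in A(X)$. If a copy of $\alpha$ in $X$ below $z$ uses a
point $p\in A(X)$, pass to a copy below $p$, and repeat. As $X$ is finite, we
reach a copy below $z$ with no point in $A(X)$, and this copy lies in $X'$.
Thus $A(X')=A(X)$. The same argument applies to $A^*$, so $R$ satisfies the
hypothesis too.

Each $\beta\in\{1,1234,1324\}$ begins with its smallest value and ends with its
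largest. Hence $X$ contains $\alpha\oplus\beta\oplus\iota_j$ if and only if
$X\cap R$ contains $\beta$. Let $\mathcal S$ be the event that $R$ contains a
square of side $\eps$. By Lemmas~\ref{lem:region} and~\ref{lem:swap}, the
left-hand side of the desired inequality is at least
\[
  g\,\E\bigl[e^{-|R|}\one_{\mathcal S}\bigr]
  =g\,\Pr(\mathcal S\text{ holds and }X\cap R=\emptyset)
  \ge g\max\bigl\{0,\ \Pr(\mathcal S)-P_t(\alpha\oplus\iota_{j+1})\bigr\}.
\]

It remains to prove that $\Pr(\mathcal S)\ge P_{t-\eps}(\alpha\oplus\iota_j)$,
and we may assume $t>\eps$. Put $A'=A\cap(0,t-\eps)^2$ and
$A''=A'+(\eps,\eps)$. Both sets are determined by $A$ and contained in it. If
$j\ge1$, then Lemma~\ref{lem:region}, applied to $A$, gives
\[
  P_{t-\eps}(\alpha\oplus\iota_j)
  =\Pr(X\cap A'\text{ contains }\iota_j)
  =\Pr(X\cap A''\text{ contains }\iota_j).
\]
If $z$ is the first point of a copy of $\iota_j$ in $X\cap A''$, then the
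square with corners $z-(\eps,\eps)$ and $z$ lies in $R$, so $\mathcal S$ holds.
If $j=0$, then $R=A$ and $P_{t-\eps}(\alpha)=\Pr(A''\ne\emptyset)$, and any
$z\in A''$ gives such a square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take a Poisson process in the plane. Let $L_t$ be the largest $j$, and $M_t$
the largest $m$, such that its restriction to $(0,t)^2$ contains $\iota_j$,
respectively $\tau_m$. By~\cite{LoganShepp,VershikKerov}, $L_t/t\to2$ in
probability. The first-moment bound $\Pr(L_t\ge k)\le t^{2k}/(k!)^2$ gives
uniform integrability, so $\E L_t\sim2t$ and $\E L_t^2\sim4t^2$.

Copies of $\tau_m$ and $\tau_{m'}$ in consecutive squares along the diagonal
form a copy of $\tau_{m+m'}$. Also $M_t$ is nondecreasing and $M_t\le L_t$.
Kingman's subadditive ergodic theorem~\cite{Kingman} therefore gives a constant
$\mu$ such that $M_t/t\to\mu$ almost surely and in mean. We will show that
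$\mu<1/2$.

Put
\[
  F_m(t)=\sum_{j\ge0}P_t(\tau_m\oplus\iota_j),\qquad
  H(t)=\sum_{m\ge0}F_m(t),
\]
where $\tau_0$ is empty. For $t>0$ we have $F_0(t)=1+\E L_t$. Using only the
nonnegativity in Lemma~\ref{lem:step}, $m$ times in succession, we get
$P_t(\tau_m\oplus\iota_j)\le P_t(\iota_{4m+j})$. At most $(L+4)^2/8$ pairs
$(m,j)$ satisfy $4m+j\le L$, so
\begin{equation}\label{eq:H}
  H(t)\le\tfrac18\E(L_t+4)^2=\bigl(\tfrac12+o(1)\bigr)t^2.
\end{equation}

Now sum Lemma~\ref{lem:step} over $j\ge0$, with $\alpha=\tau_m$. This gives
\[
  F_m(t)-\sum_{j=0}^3P_t(\tau_m\oplus\iota_j)-F_{m+1}(t)
  \ge g\bigl(F_m(t-\eps)-F_m(t)+P_t(\tau_m)\bigr).
\]
Since $1324$ contains $123$, we have
$P_t(\tau_m\oplus\iota_j)\ge P_t(\tau_{m+1})$ for $0\le j\le3$. Hence
\[
  (4+g)P_t(\tau_{m+1})
  \le F_m(t)-F_{m+1}(t)+g\bigl(F_m(t)-F_m(t-\eps)\bigr).
\]
Summing over $m\ge0$ yields
\[
  (4+g)\,\E M_t\le1+\E L_t+g\bigl(H(t)-H(t-\eps)\bigr).
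\]
Integrate this over $0<t<T$. The function $H$ is nondecreasing and vanishes for
$t\le0$, so the last term contributes at most $g\eps H(T)$. Dividing by
$T^2/2$, letting $T\to\infty$ and using \eqref{eq:H}, we obtain
\[
  (4+g)\mu\le2+g\eps.
\]

Since $\eps=2/5$, this means that $\mu\le\mu_0:=(2+0.4g)/(4+g)$, and
\[
  \frac1{16\mu_0^2}=\frac14\Bigl(1+\frac{0.2g}{4+0.8g}\Bigr)^2
  >\frac14+\frac g{41}>\frac14+2\cdot10^{-15}.
\]
Define $t$ by $t^2=(1/4+2\cdot10^{-15})n^2$. Then $\mu_0t/n$ is a constant less
than $1/4$, so $M_t<\lfloor n/4\rfloor$ with high probability. By
Lemma~\ref{lem:poisson}, with high probability $\sigma_N$ avoids
$\tau_{\lfloor n/4\rfloor}$ when $N\le\lceil(1/4+10^{-15})n^2\rceil$. This
pattern has length at most $n$, so every $n$-universal permutation contains it.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}
\subsection{The leading constant}
Let $N(n)$ be the least $N$ for which $\sigma_N$ is $n$-universal with
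probability at least $1/2$. Our theorems show that
\[
  \frac14+10^{-15}\le\liminf_{n\to\infty}\frac{N(n)}{n^2}
  \le\limsup_{n\to\infty}\frac{N(n)}{n^2}\le0.499.
\]
We expect neither bound to be sharp. The lower bound extracts its whole gain
from one configuration of seven points. The search behind the upper bound never
revises a selection, and it looks ahead only when all the remaining entries of
a gap lie on one side of the current entry.

Theorem~\ref{thm:lower} leaves room for a corrected form of Alon's conjecture.
Recall that a pattern is \emph{layered} if it is a direct sum of decreasing
patterns, as $\tau_m$ is.

\begin{question}
Does $N(n)/n^2$ converge? If so, is the limit already forced by layered
patterns?
\end{question}

\subsection{The failure probability}
He and Kwan~\cite[Conjecture~5.1]{HeKwan} conjectured that a random permutation
of length $1000n^2$ avoids any given pattern of length $n$ with probability at
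most $\exp(-n^{3/2+o(1)})$. Theorem~\ref{thm:upper} gives an exponent linear in
$n$, and we do not settle this conjecture. In our proof, a block of length $b$
has $O(b^2)$ unit squares in its support, its tests are bad with probability
$e^{-\Omega(b)}$, and it is allowed only $O(nb)$ bad shifts. The resulting
exponent is of order $nb\cdot b/b^2=n$ whatever the value of $b$, so longer
blocks alone do not improve it.

\end{document}
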